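\documentclass[a4paper,10pt]{article}
\usepackage[margin=0.85in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newcommand{\e}{\epsilon}
\newcommand{\pa}{\partial}
\newcommand{\im}{\mathrm{i}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fR}{\mathfrak{R}}
\newcommand{\sk}{\mathsf{k}}
\newcommand{\sF}{\mathsf{F}}
\newcommand{\sG}{\mathsf{G}}
\newcommand{\sL}{\mathsf{L}}
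\newcommand{\ta}{\tilde a}
\newcommand{\tb}{\tilde b}
\newcommand{\tu}{\tilde u}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\ov}[1]{\overline{#1}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\RE}{Re}
\DeclareMathOperator{\IM}{Im}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{definition}[lemma]{Definition}
\numberwithin{equation}{section}

\title{The Craik--Leibovich instability of Stokes waves with vorticity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study spanwise perturbations of periodic gravity waves with vorticity, for the three-dimensional Euler equations with a free surface. Craik and Leibovich predicted by formal averaging that small waves on a wind-driven current generate longitudinal rolls, and this is the standard explanation of Langmuir circulation. We prove that every nontrivial symmetric wave without stagnation is spectrally unstable as soon as its shear has the wind-driven sign at some depth. For each nonzero spanwise wavenumber there are infinitely many positive eigenvalues. Neither the amplitude nor the vorticity has to be small, and the depth may be finite or infinite. For small waves on a weak current of finite depth, at nonresonant wavenumbers, we determine all the unstable eigenvalues near the origin and show that they are given by the Craik--Leibovich eigenvalue problem, with an error estimate.
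\end{abstract}

\tableofcontents

\section{Introduction}

In 1938, Langmuir \cite{La} reported that the streaks of weed and foam which line up with the wind on lakes and seas mark long counter-rotating rolls beneath the surface. These rolls, now called \emph{Langmuir circulation}, are among the main agents of mixing in the upper ocean. We refer to \cite{Le83,Th} for surveys.

The standard explanation is an instability of surface waves riding on a sheared current. Craik and Leibovich \cite{CL} averaged the equations of motion over the wave period and found that the waves act on the mean flow through their Stokes drift. In 1977, Craik \cite{Cr77} and Leibovich \cite{Le77} observed that the averaged equations have growing roll solutions when the vertical gradients of the current and of the drift have the same sign. This is the \emph{Craik--Leibovich} (or CL2) instability. It was extended to strong currents by Craik \cite{Cr82} and Phillips--Wu \cite{PW}, using the Lagrangian-mean theory of Andrews--McIntyre \cite{AM}. These analyses are formal and assume a small wave slope. To our knowledge, such a growing mode has not been proved to exist for any exact water wave.

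The rigorous spectral theory of water waves has so far addressed other mechanisms. The Benjamin--Feir instability was proved by Bridges--Mielke \cite{BrM} and Nguyen--Strauss \cite{NS}. Berti--Maspero--Ventura \cite{BMV} described it completely by following the splitting of the defective eigenvalue at the origin, and Hsiao--Wang \cite{HW} did the same for deep-water gravity-capillary waves. Three-dimensional instabilities of small irrotational waves are obtained in \cite{CNS,JRSY,BMR}. In the presence of vorticity, Hur--Lin \cite{HL} treated small waves on unstable shear flows, while Chen--Nguyen \cite{CN1,CN2} and Hsiao--Hur--Yang \cite{HHY1,HHY2} recently analyzed small waves with constant vorticity. These results for rotational waves concern planar perturbations, which cannot produce longitudinal rolls.

In this paper we prove the Craik--Leibovich instability for the full Euler equations, without any smallness assumption. We also justify the predicted growth rates in the regime of small amplitude and weak shear.

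\paragraph{Langmuir instability for water waves with vorticity.}
We consider an inviscid fluid of mean depth $d\in(0,\infty]$ under unit gravity. The coordinate $x$ is the direction of propagation, $y$ is vertical and $z$ is spanwise. In the frame of the wave, a Stokes wave is a steady planar flow $\bU=(U,V)$, $2\pi$-periodic in $x$, below a surface $y=\eta(x)$. We call it \emph{regular} if it is smooth and symmetric and $U<0$, so that the wave overtakes every particle (see Definition \ref{def:wave}). We call it \emph{nontrivial} if $\eta$ is not constant.

We label each streamline $C_\beta$ by its mean height $\beta\in(-d,0]$. The \emph{shear}
\[
\omega:=U_y-V_x
\]
is constant on $C_\beta$. A wind blowing in the direction of the waves produces $\omega>0$. Let $2\pi/\nu(\beta)$ be the time that a particle on $C_\beta$ takes to cross one period, and let $\vartheta:=\arctan(V/U)$ be the slope angle of the streamlines. We introduce the \emph{drift shear}
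\begin{equation}\label{def:I}
\cI(\beta):=-\frac{\nu(\beta)^3}{\pi}\int_{C_\beta}\frac{d\vartheta}{|\bU|^2},
\end{equation}
where the integral runs over one period in the direction of increasing $x$. For an irrotational wave, $\cI$ is exactly the vertical gradient of the mean particle drift (Lemma \ref{lem:I}).

We look for solutions of the linearized equations that are $2\pi$-periodic in $x$ and proportional to $e^{\lambda t+\im\ell z}$. If a nonzero one exists, we call $\lambda$ an \emph{eigenvalue} at the spanwise wavenumber $\ell$; see \eqref{lin}--\eqref{linbc}.

\begin{theorem}[Langmuir unstable eigenvalues]\label{thm:main}
For every nontrivial regular Stokes wave, $\cI(\beta)>0$ for all $\beta\in(-d,0]$. Assume that $\omega>0$ at some point of the fluid. Then, for every real $\ell\neq0$, there are infinitely many positive eigenvalues
\[
\lambda_1\ge\lambda_2\ge\dots>0,\qquad \lambda_j\to0,
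\]
with smooth eigenfunctions. The number $\cN(\lambda)$ of those larger than $\lambda$, counted with multiplicity, satisfies
\begin{equation}\label{weyl}
\liminf_{\lambda\to0^+}\lambda\,\cN(\lambda)\ \ge\ \frac{|\ell|}{\pi}\int_{-d}^0\sqrt{\omega_+(\beta)\,\cI(\beta)}\,d\beta>0,\qquad \omega_+:=\max\{\omega,0\}.
\end{equation}
\end{theorem}

Some comments are in order.

\begin{enumerate}
\item {\sc The waves covered.} The theorem applies to every nontrivial wave on the global continua of Constantin--Strauss \cite{CS} whose vorticity function is smooth and takes the wind-driven sign somewhere. There is no threshold in the amplitude, in the strength of the current or in the spacing of the rolls.

\item {\sc Growth rates.} For a wave of small amplitude $\e$ on a shear of small size $\gamma$, Theorem \ref{thm:complete} identifies the eigenvalues near the origin with the Craik--Leibovich growth rates, which are of order $\e\sqrt\gamma$. It also shows that no growth of this order occurs near the origin when $\omega\le0$.

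\item {\sc Relation with \cite{HW}.} There, as in \cite{BMV}, a defective eigenvalue of multiplicity four splits. After a Hamiltonian and reversible block-decoupling, the sign of a product of two coefficients decides stability. We transfer this scheme to a defective eigenvalue of \emph{infinite} multiplicity, and the deciding product is $\omega\,\cI$. Reversibility also makes one step of the decoupling possible at arbitrary amplitude.

\item {\sc Comparison with previous results.} By \eqref{def:I}, $-\omega\cI$ is a weighted average along a streamline of vorticity times curvature, that is, of Rayleigh's discriminant. Theorem \ref{thm:main} is thus an analogue of Synge's theorem \cite{Sy} for circular vortices (see \cite[Section 2.3]{Ga}). Here the variables do not separate and the curvature changes sign on each streamline. For non-circular flows, centrifugal modes were constructed formally by Bayly \cite{Ba} in the limit $\ell\to\infty$. The short-wave criteria of \cite{FV,LH}, applied to Gerstner's wave in \cite{Leb}, detect the growth of wave packets but do not yield eigenvalues.
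\end{enumerate}

Our results are spectral and inviscid. We do not prove nonlinear instability, which is known for unstable vortex columns \cite{AO}. We also make no claim about waves with stagnation points, or about large waves with $\omega\le0$ everywhere.

\section{The full Langmuir spectrum of Stokes waves with vorticity}

This section sets up the eigenvalue problem and states the second result, Theorem \ref{thm:complete}.

\paragraph{The water-wave equations.}
The velocity $\mathbf v=(v_1,v_2,v_3)$ and the pressure $P$ solve
\begin{equation}\label{euler}
\pa_t\mathbf v+\mathbf v\cdot\nabla\mathbf v+\nabla(P+y)=0,\qquad \dv\mathbf v=0\qquad\text{in }\{-d<y<\eta(t,x,z)\}.
\end{equation}
On the free surface, $P=0$ and $\eta_t+v_1\eta_x+v_3\eta_z=v_2$. If $d<\infty$, then $v_2=0$ on the bed $y=-d$.

\paragraph{Stokes waves.}
We work in the frame that moves with the wave.

\begin{definition}\label{def:wave}
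A \emph{regular Stokes wave} is a steady solution $\mathbf v=(U,V,0)$, $P$, $\eta$, smooth up to the boundary, independent of $z$ and $2\pi$-periodic in $x$, such that $\eta$ has zero mean, $\eta,U,P$ are even in $x$, $V$ is odd in $x$, and $\sup U<0$. If $d=\infty$, we also require that $\bU=(U,V)$ is bounded with all its derivatives and that $\nabla\bU\to0$ uniformly as $y\to-\infty$.
\end{definition}

Let $s$ be the stream function, $\nabla s=(V,-U)$. Its level sets are even periodic graphs $y=h(x,s)$ with $h_s=-1/U>0$. We set
\begin{equation}\label{coords}
\beta:=\frac1{2\pi}\int_0^{2\pi}h\,dx,\qquad \frac1\nu=\frac1{2\pi}\int_0^{2\pi}h_s\,dx,\qquad \alpha:=\nu\int_0^x h_s\,dx' .
\end{equation}
Then $(\alpha,\beta)\in\T\times(-d,0)$, with $\T:=\R/2\pi\mathbb Z$, are coordinates in the fluid, and $d\alpha\wedge d\beta=dx\wedge dy$. We write $(x,y)=\Phi(\alpha,\beta)$ and regard all functions as functions of $(\alpha,\beta)$. A prime denotes $d/d\beta$, and $\av{f}$ is the average of $f$ in $\alpha$. By construction,
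\begin{equation}\label{straight}
\bU=-\nu(\beta)\Phi_\alpha,\qquad D:=\bU\cdot\nabla=-\nu(\beta)\pa_\alpha .
\end{equation}
The map $\alpha\mapsto-\alpha$ corresponds to $x\mapsto-x$. We shall use the coefficients
\begin{equation}\label{coeff}
E:=|\Phi_\alpha|^2,\qquad \sk:=\frac{\Phi_\alpha\cdot\Phi_\beta}{E},\qquad \fa(\alpha):=-P_\beta|_{\beta=0}=\Phi_\beta\cdot\big(\nu^2\Phi_{\alpha\alpha}+(0,1)\big)\big|_{\beta=0},
\end{equation}
where the last identity is \eqref{euler}. The function $\fa$ is even. Also when $d=\infty$, the functions $\Phi_\alpha,\Phi_\beta,\nu,\omega$ are bounded with all their derivatives, and $E$ and $\nu$ have positive lower bounds. We put $\nu_*:=\inf\nu$.

\paragraph{Linearization.}
Fix $\ell\ne0$. Let $u=(u_1,u_2)$ be the perturbation of the velocity in the $(x,y)$-plane, and let $w$, $p$, $\zeta$ be those of the spanwise velocity, of the pressure and of the surface. From now on $\nabla$ and $\dv$ act in the $(x,y)$-plane. Solutions proportional to $e^{\lambda t+\im\ell z}$ satisfy
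\begin{equation}\label{lin}
(\lambda+D)u+u\cdot\nabla\bU+\nabla p=0,\qquad(\lambda+D)w+\im\ell p=0,\qquad \dv u+\im\ell w=0,
\end{equation}
together with
\begin{equation}\label{linbc}
\lambda\zeta+\frac{d}{dx}(U\zeta)=u_2-\eta_xu_1\quad\text{and}\quad p+P_y\zeta=0\quad\text{on }y=\eta,\qquad u_2=0\quad\text{on }y=-d.
\end{equation}
The last condition is dropped if $d=\infty$, here and below. We say that $\lambda$ is an \emph{eigenvalue} if \eqref{lin}--\eqref{linbc} has a nonzero solution which is $2\pi$-periodic in $x$ and lies in every Sobolev space $H^k$ over one period. Its \emph{multiplicity} is the dimension of the space of such solutions.

\paragraph{The eigenvalue zero of a laminar flow.}
Suppose that $\bU=(U(y),0)$. For any function $b(y)$ vanishing on the surface and on the bed, the field
\[
(u_1,u_2,w)=\big(-t\,U_y\,b,\ b,\ \im\ell^{-1}b_y\big)e^{\im\ell z}
\]
solves the linearized evolution equations with $p=\zeta=0$. A steady roll feeds a linearly growing streak; this is the lift-up effect \cite{EP}. Hence, if $U_y\not\equiv0$, zero is an eigenvalue with infinitely many Jordan chains of length two. The Langmuir modes arise when a wave splits these chains.

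\paragraph{Small waves on a weak current.}
Let $d<\infty$ and set
\[
c:=\sqrt{\tanh d},\qquad \phi(\beta):=\frac{\sinh(\beta+d)}{\sinh d},\qquad \gamma:=\max|\omega|,\qquad\delta:=\e+\gamma .
\]
We say that a regular Stokes wave is \emph{weakly nonlinear}, with amplitude $\e\ge0$ and constant $M$, if
\begin{equation}\label{weak}
\big\|\Phi-(\alpha,\beta)-\e\,(-\phi'\sin\alpha,\ \phi\cos\alpha)\big\|_{C^2}\le M\e\delta,\qquad|\nu(0)-c|\le M\delta .
\end{equation}
The classical small-amplitude waves satisfy \eqref{weak}; see Appendix \ref{app}. The Stokes drift of the linear wave is
\[
U_S(\beta):=\e^2c\,\frac{\cosh2(\beta+d)}{2\sinh^2d},\qquad U_S'=2\e^2c\,\phi\phi' ,
\]
and the inviscid Craik--Leibovich eigenvalue problem \cite{Cr77,Le77} reads
\begin{equation}\label{CLeq}
\sigma^2(\ell^2b-b'')=\ell^2\,\omega\,U_S'\,b,\qquad b(-d)=b(0)=0 .
\end{equation}
With $\cM[b]:=\int_{-d}^0(|b|^2+\ell^{-2}|b'|^2)\,d\beta$, we define $\sigma_j\ge0$, $j\geq1$, by
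\begin{equation}\label{sigma}
\sigma_j^2:=\sup_{\substack{W\subset H^1_0(-d,0)\\ \dim W=j}}\ \inf_{b\in W\setminus\{0\}}\ \frac1{\cM[b]}\int_{-d}^0\omega\,U_S'\,|b|^2\,d\beta .
\end{equation}
If $\e>0$ and $\omega>0$ somewhere, these are the positive growth rates of \eqref{CLeq}. If $\omega\le0$, they all vanish.

We exclude the wavenumbers at which an oblique linear wave is steady in the moving frame. These form the resonant set
\begin{equation}\label{res}
\fR:=\big\{(d,\ell)\in(0,\infty)^2:\ K_n\tanh(K_nd)=n^2\tanh d\ \text{ for some }n\ge2\big\},\qquad K_n:=\sqrt{n^2+\ell^2}.
\end{equation}
For each depth, the resonant values of $\ell$ form a sequence tending to infinity.

\begin{theorem}[Complete Langmuir spectrum]\label{thm:complete}
Let $M>0$ and let $\mathcal C$ be a compact subset of $(0,\infty)^2\setminus\fR$. There exist $r_0,\delta_0,C>0$ such that the following holds for every $(d,\ell)\in\mathcal C$ and every wave of mean depth $d$ satisfying \eqref{weak} with $\e+\gamma<\delta_0$.
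\begin{enumerate}
\item[(i)] Every eigenvalue with $\RE\lambda>0$ and $|\lambda|<r_0$ is real.
\item[(ii)] List these eigenvalues with multiplicity as $\lambda_1\ge\lambda_2\ge\dots$, completing the list with zeros if it is finite. Then
\begin{equation}\label{rate}
|\lambda_j^2-\sigma_j^2|\le C\,\gamma\,\e^2(\e+\gamma)\qquad\text{for all }j\ge1 .
\end{equation}
\end{enumerate}
\end{theorem}

For example, if the shear is constant and positive, then $\sigma_j^2$ is a positive multiple of $\gamma\e^2$, and $\lambda_j=\sigma_j(1+\cO(\e+\gamma))$ for each fixed $j$. No relation between $\e$ and $\gamma$ is required. The scaling $\gamma\sim\e^2$ of the classical theory is a special case.

\paragraph{Ideas and plan of the proof.}
In Section \ref{sec:I} we prove that $\cI>0$. The slope angle and the dynamic pressure satisfy generalized Cauchy--Riemann equations, which turn \eqref{def:I} into the integral of a square.

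In Section \ref{sec:rep} we integrate the transport operator along the streamlines, as in the work of Lin \cite{Lin} and Hur--Lin \cite{HL} on planar perturbations. The eigenvalue problem becomes a form $\cF_\lambda$, equal to the kinetic energy plus a compact term. It has a double pole at $\lambda=0$, which carries the Jordan chains.

In Section \ref{sec:BD} we decouple the rolls from the other degrees of freedom. Since the resonant block is infinite dimensional, we use Schur complements in place of the similarity transformations of \cite{BMV,HW}. To prove Theorem \ref{thm:main}, we compose $\cF_\lambda$ with the reflection $x\mapsto-x$, which makes it Hermitian for real $\lambda$. On odd fields it is negative, up to a number of directions that is bounded independently of $\lambda$. Once these fields are eliminated, the reduced form on rolls $b(\beta)$ is bounded above, up to small errors, by
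\[
\int\big(\ell^{-2}|b'|^2+C|b|^2-\lambda^{-2}\omega\,\cI\,|b|^2\big)\,d\beta .
\]
Its Morse index diverges as $\lambda\to0^+$, and each change of the index produces an eigenvalue. A count of this type for an indefinite operator was used by Lin--Strauss \cite{LS} for the Vlasov--Maxwell system. To prove Theorem \ref{thm:complete}, we eliminate everything except the rolls, and obtain a form that is analytic and strictly increasing in $\lambda^2$.

\section{The Sign of the Drift Shear}\label{sec:I}

For planar vectors $X,Y$ we write $X\wedge Y:=X_1Y_2-X_2Y_1$. Then $\Phi_\alpha\wedge\Phi_\beta=1$ and
\begin{equation}\label{bracket}
X\cdot(Y\cdot\nabla)\bU-Y\cdot(X\cdot\nabla)\bU=\omega\,X\wedge Y .
\end{equation}

\begin{lemma}\label{lem:I}
The drift shear satisfies
\begin{equation}\label{Iid}
\cI=-2\nu\,\av{\vartheta_\alpha/E}=-\nu'-\omega\,\av{1/E}.
\end{equation}
In particular, if $\omega\equiv0$, then $\cI$ is the derivative of the mean particle velocity $-\nu$.
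\end{lemma}

\begin{proof}
The first identity is \eqref{def:I}, because $|\bU|^2=\nu^2E$. Formula \eqref{bracket} with $X=\Phi_\alpha$, $Y=\Phi_\beta$, together with \eqref{straight}, gives
\[
\omega=-\nu'E-\nu\,(\Phi_\alpha\cdot\Phi_{\alpha\beta}-\Phi_\beta\cdot\Phi_{\alpha\alpha}).
\]
With $\mathbf t:=(\cos\vartheta,\sin\vartheta)$ and $\mathbf n:=(-\sin\vartheta,\cos\vartheta)$ we have $\Phi_\alpha=E^{1/2}\mathbf t$ and $\Phi_\beta=\sk\Phi_\alpha+E^{-1/2}\mathbf n$. Differentiating in $\alpha$,
\[
\Phi_\alpha\cdot\Phi_{\alpha\beta}=E\sk_\alpha+\tfrac12\sk E_\alpha-\vartheta_\alpha,\qquad\Phi_\beta\cdot\Phi_{\alpha\alpha}=\tfrac12\sk E_\alpha+\vartheta_\alpha .
\]
Hence $\nu'+\omega/E=-\nu\sk_\alpha+2\nu\vartheta_\alpha/E$, and we average in $\alpha$.
\end{proof}

\begin{lemma}\label{lem:pos}
For a nontrivial regular Stokes wave, $\cI(\beta_0)>0$ for every $\beta_0\in(-d,0]$.
\end{lemma}

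\begin{proof}
Let $Q:=P+y$. Since $|\bU|^2\nabla\vartheta=U\nabla V-V\nabla U$ and $\dv\bU=0$, the steady Euler equations read
\begin{equation}\label{CR}
Q_x=|\bU|^2\vartheta_y,\qquad Q_y=-|\bU|^2\vartheta_x .
\end{equation}
In particular $\dv(|\bU|^2\nabla\vartheta)=0$, an equation used by Hamel--Nadirashvili \cite{HN}.

By Bernoulli's law, $\frac12|\bU|^2+Q$ equals a constant $Q_0$ on $C_{\beta_0}$. The values of $Q$ on this curve fill a compact subinterval of $(-\infty,Q_0)$. Choose a bounded smooth function $f:\R\to\R$, with positive derivative $\dot f$, that coincides with $t\mapsto1/(2Q_0-2t)$ on this subinterval. Then $|\bU|^{-2}=f(Q)$ on $C_{\beta_0}$. By \eqref{CR}, and since $\Phi$ has Jacobian one,
\[
\frac{d}{d\beta}\av{f(Q)\vartheta_\alpha}=\av{\dot f(Q)(Q_\beta\vartheta_\alpha-Q_\alpha\vartheta_\beta)}=-\av{\dot f(Q)\,|\bU|^2|\nabla\vartheta|^2}.
\]
Moreover $\av{f(Q)\vartheta_\alpha}\to0$ as $\beta\to-d$. In finite depth this holds because $\vartheta=0$ on the bed, and in infinite depth because $\nabla\bU\to0$. Therefore
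\[
\cI(\beta_0)=2\nu(\beta_0)^3\int_{-d}^{\beta_0}\av{\dot f(Q)\,|\bU|^2|\nabla\vartheta|^2}\,d\beta\ \ge0 .
\]
If this vanishes, $\vartheta$ is constant below $C_{\beta_0}$, and the constant is zero because the streamlines are periodic. A solution of a second-order elliptic equation with smooth coefficients that vanishes on an open subset of a connected domain vanishes identically \cite{Ar}. Thus $\vartheta\equiv0$ and the surface is flat, a contradiction.
\end{proof}

\section{Hamiltonian and Reversible Representation of the Eigenvalue Problem}\label{sec:rep}

We describe a planar field $u$ by its components
\begin{equation}\label{comp}
u=a\,\Phi_\alpha+b\,\Phi_\beta,\qquad A:=u\cdot\Phi_\alpha=E(a+\sk b),\qquad B:=u\cdot\Phi_\beta=E\sk a+|\Phi_\beta|^2b,
\end{equation}
and write $u=(a,b)$. Since $\Phi$ preserves area, $\dv u=a_\alpha+b_\beta$. We abbreviate $\int f:=\int_{-d}^0\av f\,d\beta$, and $\av f_0$ denotes the average at $\beta=0$. Let
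\[
\cX:=\{u\in L^2:\ \dv u\in L^2,\ b|_{\beta=-d}=0\},\qquad(u,\tu):=\int u\cdot\ov{\tu}+\ell^{-2}\int\dv u\ \ov{\dv\tu},
\]
with norm $\|\cdot\|$. By the last equation in \eqref{lin}, $\|u\|^2$ is proportional to the kinetic energy of $(u,w)$.

The Fourier coefficients in $\alpha$ satisfy $\hat b_n'=(\widehat{\dv u})_n-\im n\hat a_n$. Together with $|\hat b_n(0)|^2\le C\|\hat b_n\|_{L^2}\|\hat b_n\|_{H^1}$, this gives
\begin{equation}\label{trace}
\|\hat b_n\|_{H^1(-d,0)}\le C(1+|n|)\|u\|,\qquad\|b(\cdot,0)\|_{H^{-1/2}(\T)}\le C\|u\| .
\end{equation}

For $\lambda\in\Lambda:=\{\RE\lambda\ne0\}\cup\{0<|\lambda|<\nu_*\}$, the operator $R=R_\lambda:=(\lambda+D)^{-1}$ multiplies the $n$-th coefficient by $(\lambda-\im n\nu(\beta))^{-1}$. We split it as
\[
R_\lambda f=\lambda^{-1}\av f+R^\sharp_\lambda f,
\]
where $R^\sharp_\lambda$ acts on the modes $n\neq0$ and is holomorphic also at $\lambda=0$. For $u=(a,b)$ and $\tu=(\ta,\tb)$ in $\cX$ we define
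\begin{equation}\label{form}
\begin{aligned}
\cF_\lambda[u,\tu]&:=(u,\tu)+\cK_\lambda[u,\tu],\\
\cK_\lambda[u,\tu]&:=\int\omega\Big(Rb\ \ov{\ta}-Ra\ \ov{\tb}+\nu'R^2b\ \ov{\tb}\Big)+\big\langle R(\fa Rb)\ \ov{\tb}\big\rangle_0 .
\end{aligned}
\end{equation}
These forms are bounded, by \eqref{trace} and because $R$ gains one derivative in $\alpha$. We identify a bounded form with the operator that represents it. Its kernel is the set of $u$ for which it vanishes against all $\tu$.

\begin{lemma}\label{lem:equiv}
Let $\RE\lambda>0$. The map $(u,w,p,\zeta)\mapsto u$ is a bijection from the space of solutions of \eqref{lin}--\eqref{linbc} lying in every $H^k$ onto $\ker\cF_\lambda$.
\end{lemma}

\begin{proof}
\emph{The equations in the coordinates $(\alpha,\beta)$.} By \eqref{straight}, $D\Phi_\alpha=(\Phi_\alpha\cdot\nabla)\bU$ and $D\Phi_\beta=(\Phi_\beta\cdot\nabla)\bU+\nu'\Phi_\alpha$. We take the scalar product of the first equation in \eqref{lin} with $\Phi_\alpha$ and with $\Phi_\beta$, and use \eqref{bracket}. This gives
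\begin{equation}\label{AB}
(\lambda+D)A+\omega b+p_\alpha=0,\qquad(\lambda+D)B-\nu'A-\omega a+p_\beta=0 .
\end{equation}
Put $w=\im\ell q$. The other two equations become $p=-(\lambda+D)q$ and $\dv u=\ell^2q$.

On the surface put $\rho:=\beta_y\zeta$. There we have $U=-\nu\beta_y$, $P_y=-\fa\beta_y$ and $b=\beta_y(u_2-\eta_xu_1)$. Hence the surface conditions read $(\lambda+D)\rho=b$ and $p=\fa\rho$.

We now insert $p_\alpha=-(\lambda+D)q_\alpha$ and $p_\beta=-(\lambda+D)q_\beta+\nu'q_\alpha$ in \eqref{AB}, and invert $\lambda+D$. The problem is equivalent to
\begin{equation}\label{sys}
\begin{gathered}
q_\alpha=A+\omega Rb,\qquad q_\beta=B-\omega Ra+\omega\nu'R^2b,\qquad\dv u=\ell^2q,\\
q=-R(\fa Rb)\ \text{ at }\beta=0,\qquad b=0\ \text{ at }\beta=-d .
\end{gathered}
\end{equation}
The unknowns $w$, $p$ and $\rho=Rb|_{\beta=0}$ are determined by $u$.

\emph{Weak formulation.} For $q\in H^1$ and $\tu\in\cX$ we have Green's formula
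\[
\int\big(q_\alpha\ov{\ta}+q_\beta\ov{\tb}\big)=-\int q\,\ov{\dv\tu}+\big\langle q\,\ov{\tb}\big\rangle_0 .
\]
Since $u\cdot\ov{\tu}=A\ov{\ta}+B\ov{\tb}$, system \eqref{sys} implies $\cF_\lambda[u,\tu]=0$. Conversely, let $u\in\ker\cF_\lambda$ and $q:=\ell^{-2}\dv u$. Compactly supported test fields give the first two equations of \eqref{sys}, so that $q\in H^1$. General test fields then give the condition at $\beta=0$.

\emph{Regularity.} Let $\pa_\alpha$ act on the components $(a,b)$, and suppose that $\pa_\alpha^ju\in\cX$ for $j\le k$. The functions that multiply $\ov{\ta}$ and $\ov{\tb}$ in the integral in \eqref{form} then have $k+1$ derivatives in $\alpha$ in $L^2$. By \eqref{trace}, the boundary function $R(\fa Rb)$ lies in $H^{k+3/2}(\T)$. The scalar product of $\cX$ has smooth bounded coefficients. Taking difference quotients in $\alpha$ in the identity $(u,\tu)=-\cK_\lambda[u,\tu]$, we get $\pa_\alpha^{k+1}u\in\cX$. Thus all $\alpha$-derivatives of $u$ and $q$ are in $L^2$.

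By \eqref{comp} and the first equation in \eqref{sys}, $a=(q_\alpha-\omega Rb)/E-\sk b$. Hence the other two equations express $q_\beta$ and $b_\beta$ through $(q,b)$ by means of $\pa_\alpha$, $R$ and smooth bounded coefficients. Since $[\pa_\beta,R]=\nu'\pa_\alpha R^2$, induction on the number of $\beta$-derivatives shows that all derivatives are in $L^2$.
\end{proof}

The reflection $x\mapsto-x$ acts on $\cX$ as the unitary involution
\[
\cS(a,b)(\alpha,\beta):=(-a,b)(-\alpha,\beta).
\]
We denote its eigenspaces by $\cX_\pm:=\ker(\cS\mp\mathrm{Id})$. We also introduce the space of \emph{rolls} and a complement,
\[
\cH:=\{(0,b)\in\cX:\ b=b(\beta)\},\qquad\cZ:=\{(a,b)\in\cX:\ \av b=0\}.
\]
Then $\cX=\cH\oplus\cZ$, $\cH\subset\cX_+$ and $\cX_-\subset\cZ$. We identify $\cH$ with the functions $b\in H^1(-d,0)$ that vanish on the bed.

\begin{lemma}\label{lem:struct}
The following properties hold.
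\begin{enumerate}
\item[(i)] $\cK_\lambda$ is compact and holomorphic in $\lambda\in\Lambda$, and $\|\cK_\lambda\|\to0$ as $\lambda\to+\infty$.
\item[(ii)] $\cF_\lambda$ is Hamiltonian and reversible, in the sense that
\begin{equation}\label{sym}
\cF_\lambda[u,\tu]=\ov{\cF_{-\bar\lambda}[\tu,u]},\qquad\cF_\lambda[u,\tu]=\cF_{-\lambda}[\cS u,\cS\tu].
\end{equation}
\item[(iii)] On $\cZ\times\cZ$, $\cK_\lambda$ extends holomorphically to $\lambda=0$, with compact values.
\item[(iv)] For $u=(0,b)$, $u_1=(0,b_1)$ in $\cH$ and $v=(\ta,\tb)\in\cZ$,
\begin{align}
\cF_\lambda[u,u_1]&=(u,u_1)+\lambda^{-2}\Big(\int\omega\nu'\,b\,\ov{b_1}+\av\fa\,b(0)\ov{b_1(0)}\Big),\label{HH}\\
\cF_\lambda[u,v]&=(u,v)+\lambda^{-1}\Big(\int\omega\,b\,\ov{\ta}+b(0)\big\langle R^\sharp_\lambda\fa\ \ov{\tb}\big\rangle_0\Big).\label{HZ}
\end{align}
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The multiplier of $R$ is holomorphic and bounded by $C/(1+|n|)$, locally uniformly in $\Lambda$. Hence the integral in \eqref{form} is the norm limit of its truncations to finitely many modes. Each term of a truncation contains a factor $\omega\hat b_n$ or the corresponding factor for $\tu$. The map $u\mapsto\omega\hat b_n\in L^2(-d,0)$ is compact by \eqref{trace} and Rellich's theorem; if $d=\infty$ we also use that $\omega\to0$ at great depth.

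The boundary term equals $\av{\fa\,Rb\ \ov{R^*\tb}}_0$. It is compact because $R$ and $R^*$ map $H^{-1/2}(\T)$ compactly into $L^2(\T)$. For real $\lambda\geq1$, the norm of $R$ is at most $1/\lambda$ on $L^2$. From $H^{-1/2}(\T)$ to $L^2(\T)$, the norms of $R$ and $R^*$ are at most $C\lambda^{-1/2}$. This proves the decay.

(ii) The first identity follows from $R_\lambda^*=-R_{-\bar\lambda}$. The second holds because $\fa$ is even and the reflection in $\alpha$ conjugates $R_{-\lambda}$ to $-R_\lambda$.

(iii) If $\av b=\av\tb=0$, every $R$ in \eqref{form} can be replaced by $R^\sharp$. The argument for (i) then applies near $\lambda=0$.

(iv) This is \eqref{form} with $a=0$ and $Rb=b/\lambda$.
\end{proof}

By (i) and the analytic Fredholm theorem, the eigenvalues in $\{\RE\lambda>0\}$ are isolated and have finite multiplicity, and the real ones are bounded. Thus $\cN(\lambda)<\infty$ for every $\lambda>0$.

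\section{Block-Decoupling}\label{sec:BD}

\subsection{Decoupling at Arbitrary Amplitude}

In this subsection $\lambda$ is real and positive. By \eqref{sym} the form
\[
\cB_\lambda[u,\tu]:=\cF_\lambda[u,\cS\tu]
\]
is Hermitian. It has the same kernel as $\cF_\lambda$, and it equals $\cS$ plus a compact operator. We fix a compact interval $J\subset(-d,0)$ and a number $\tau\in(0,\frac12)$.

\begin{lemma}\label{lem:Y}
There is a closed subspace $\cY\subset\cX_-$, of finite codimension $n_\infty$ in $\cX_-$, such that for all $\lambda>0$ and all $v=(\ta,\tb)\in\cY$
\begin{equation}\label{Yest}
\cB_\lambda[v,v]\le-(1-\tau)\|v\|^2,\qquad\|\av{\sk\tb}\|_{L^2(J)}\le\tau\|v\| .
\end{equation}
\end{lemma}

\begin{proof}
On $\cX_-$ we have $\cB_\lambda[v,v]=-\|v\|^2-\cK_\lambda[v,v]$. Since $\cX_-\subset\cZ$, Lemma \ref{lem:struct} (i) and (iii) show that the restrictions of $\cK_\lambda$ to $\cX_-$ form a norm-continuous family of compact forms on the compact interval $[0,+\infty]$. Finitely many finite-rank forms approximate this family within $\tau$. On the intersection of their kernels the first inequality holds.

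Next, $\av{\sk\tb}'=\av{\sk_\beta\tb+\sk\dv v+\sk_\alpha\ta}$. Hence $v\mapsto\av{\sk\tb}$ is bounded from $\cX$ to $H^1(J)$, and so compact into $L^2(J)$. The second inequality therefore holds on a further subspace of finite codimension.
\end{proof}

Write $\cB_\lambda$ as a block operator on $\cX=\cY^\perp\oplus\cY$. By \eqref{Yest} the block $\cB_{22}$ on $\cY$ is negative and invertible. We define the Schur complement
\begin{equation}\label{schur}
\sG(\lambda):=\cB_{11}-\cB_{12}\cB_{22}^{-1}\cB_{21},\qquad(\sG(\lambda)u,u)=\max_{v\in\cY}\cB_\lambda[u+v,u+v],\quad u\in\cY^\perp .
\end{equation}
The map $u\mapsto u-\cB_{22}^{-1}\cB_{21}u$ is a bijection from $\ker\sG(\lambda)$ onto $\ker\cF_\lambda$.

\begin{lemma}\label{lem:count}
The number $n(\lambda)$ of negative eigenvalues of $\sG(\lambda)$ is finite, and $\cN(\lambda)\ge n(\lambda)-n_\infty$.
\end{lemma}

\begin{proof}
The space $\cY^\perp$ is the orthogonal sum of $\cX_+$ and of an $n_\infty$-dimensional subspace of $\cX_-$. Both $\cY$ and $\cY^\perp$ are invariant under $\cS$, so $\cB_{12}$ is compact. Thus $\sG(\lambda)$ is a self-adjoint compact perturbation of the identity, continuous in $\lambda$. It converges in norm to $\cS|_{\cY^\perp}$ as $\lambda\to+\infty$.

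Let $\mu_1(\lambda)\le\mu_2(\lambda)\le\dots$ be its min-max values. They are continuous, they are eigenvalues when they are smaller than $1$, and $\mu_j(\lambda)\to1$ as $\lambda\to+\infty$ for $j>n_\infty$. If $n_\infty<j\le n(\lambda)$, then $\mu_j(\lambda)<0$, so $\mu_j$ vanishes at some point of $(\lambda,\infty)$. If $k$ of these functions vanish at the same point, the kernel there has dimension at least $k$. We conclude by Lemma \ref{lem:equiv}.
\end{proof}

\begin{lemma}\label{lem:upper}
There is a constant $C$, independent of $\tau$ and $\lambda$, such that for every $b\in H^1_0(J)$ the roll $u=(0,b)$ satisfies
\begin{equation}\label{upper}
(\sG(\lambda)u,u)\le\int_J\Big(\ell^{-2}|b'|^2+C|b|^2-\lambda^{-2}(\omega\,\cI-C\tau)|b|^2\Big)d\beta .
\end{equation}
\end{lemma}

\begin{proof}
We have $u\in\cX_+\subset\cY^\perp$ and $b(0)=0$. By \eqref{HH},
\begin{equation}\label{diag}
\cB_\lambda[u,u]=\int_J\Big(\ell^{-2}|b'|^2+\av{|\Phi_\beta|^2}|b|^2+\lambda^{-2}\omega\nu'|b|^2\Big)d\beta .
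\end{equation}
Let $v=(\ta,\tb)\in\cY$. Then $(u,v)=0$, and \eqref{HZ} gives $\cB_\lambda[u,v]=-\lambda^{-1}\int\omega b\,\ov{\ta}$. By \eqref{comp},
\[
\ta=\frac{v\cdot\Phi_\alpha}{E}-\sk\tb,\qquad\Big|\frac{v\cdot\Phi_\alpha}{E}\Big|\le E^{-1/2}|v| .
\]
The Cauchy--Schwarz inequality and \eqref{Yest} yield
\[
|\cB_\lambda[u,v]|\le\lambda^{-1}\big(N+C\tau\|b\|_{L^2}\big)\|v\|,\qquad N^2:=\int_J\omega^2\av{1/E}\,|b|^2\,d\beta .
\]
Using \eqref{Yest} once more,
\[
2\RE\cB_\lambda[u,v]+\cB_\lambda[v,v]\le\frac{(N+C\tau\|b\|_{L^2})^2}{\lambda^2(1-\tau)}\le\lambda^{-2}\big(N^2+C_1\tau\|b\|_{L^2}^2\big).
\]
We add this to \eqref{diag} and recall \eqref{schur}. By Lemma \ref{lem:I}, $\omega\nu'+\omega^2\av{1/E}=-\omega\cI$, which proves \eqref{upper}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The positivity of $\cI$ is Lemma \ref{lem:pos}. Take finitely many intervals $J_i\subset J$ with disjoint interiors, and constants $m_i>0$ such that $\omega\cI-C\tau\ge m_i$ on $J_i$. Consider the Dirichlet sine functions of $J_i$, extended by zero, whose index $k\geq1$ satisfies
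\[
\frac{\pi^2k^2}{\ell^2|J_i|^2}+C<\frac{m_i}{\lambda^2}.
\]
The right-hand side of \eqref{upper} is negative definite on the span of all these functions. Hence
\[
n(\lambda)\ge\frac{|\ell|}{\pi\lambda}\sum_i|J_i|\sqrt{m_i}-\cO(1)\qquad\text{as }\lambda\to0^+ .
\]
The number $n_\infty$ does not depend on $\lambda$. By Lemma \ref{lem:count}, and taking the supremum over the lower Riemann sums,
\[
\liminf_{\lambda\to0^+}\lambda\,\cN(\lambda)\ge\frac{|\ell|}\pi\int_J\sqrt{(\omega\cI-C\tau)_+}\,d\beta .
\]
The left-hand side does not depend on $\tau$ or $J$. Letting $\tau\to0$ and then $J\uparrow(-d,0)$, we obtain \eqref{weyl}. The integral there is positive, because $\omega>0$ on an interval and $\cI>0$. Thus $\cN(\lambda)\to\infty$ as $\lambda\to0^+$. Since $\cN(\lambda)$ is finite for each $\lambda>0$, the positive eigenvalues form a sequence tending to zero.
\end{proof}

\subsection{Complete Decoupling for Weakly Nonlinear Waves}

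We now assume the hypotheses of Theorem \ref{thm:complete}, with $\delta$ small. All constants depend only on $M$ and $\mathcal C$. From \eqref{weak} and \eqref{coeff} we obtain, uniformly,
\begin{equation}\label{small}
E-1,\quad\sk,\quad|\Phi_\beta|^2-1,\quad\fa-1\ =\ \cO(\e).
\end{equation}
More precisely, $1/E-1=2\e\phi'\cos\alpha+\cO(\e\delta)$ and $\vartheta_\alpha=-\e\phi\cos\alpha+\cO(\e\delta)$. Since $\av{\vartheta_\alpha}=0$, the first identity in \eqref{Iid} gives $\cI/\nu=2\e^2\phi\phi'+\cO(\e^2\delta)$. The second one then gives $\nu'=\cO(\gamma+\e^2\nu)$. Together with \eqref{weak}, this proves
\begin{equation}\label{small2}
\nu=c+\cO(\delta),\qquad\nu'=\cO(\delta),\qquad\cI=U_S'+\cO(\e^2\delta),
\end{equation}
and justifies the estimate of $\fa$ in \eqref{small}, which uses that $\nu(0)$ is bounded.

Let $\sF_\lambda$ be the operator on $\cZ$ that represents the restriction of $\cF_\lambda$.

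\begin{lemma}\label{lem:inv}
There are $r_0\in(0,\nu_*/4)$ and $C>0$ such that $\|\sF_\lambda^{-1}\|\le C$ for $|\lambda|\le2r_0$ and $\delta$ small.
\end{lemma}

\begin{proof}
Let $(\cdot,\cdot)_\flat$ be the scalar product of $\cX$ for $\Phi=\mathrm{Id}$. For $n\ne0$ and small $\lambda$, the multiplier of $R^\sharp_\lambda$ differs from $(-\im nc)^{-1}$ by $\cO((\delta+|\lambda|)/|n|)$. By \eqref{trace}, \eqref{small} and \eqref{small2}, the form $\cF_\lambda$ on $\cZ$ is therefore $\cO(\delta+|\lambda|)$-close in norm to the Hermitian form
\[
\cF^\flat[v,v]:=(v,v)_\flat-\sum_{n\ne0}\frac{|\hat b_n(0)|^2}{n^2c^2},\qquad v=(a,b).
\]
Let $q_n:=e^{\im n\alpha}\cosh(K_n(\beta+d))/\cosh(K_nd)$ and $e_n:=(\pa_\alpha q_n,\pa_\beta q_n)$. Since $\dv e_n=\ell^2q_n$, Green's formula gives $(v,e_n)_\flat=\hat b_n(0)$. In particular the $e_n$ are orthogonal and $(e_n,e_n)_\flat=K_n\tanh(K_nd)$. Hence $\cF^\flat$ is the identity on the orthogonal complement of the $e_n$, and on $e_n$ it has the eigenvalue
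\[
1-\frac{K_n\tanh(K_nd)}{n^2\tanh d}.
\]
This number is negative for $|n|=1$, it is nonzero for $|n|\ge2$ by \eqref{res}, and it tends to $1$ as $|n|\to\infty$. It is thus bounded away from zero, uniformly on $\mathcal C$. A Neumann series concludes the proof.
\end{proof}

Define $\sL_\lambda:\cH\to\cZ$ by $(\sL_\lambda u,v):=\lambda\cF_\lambda[u,v]$. By \eqref{HZ} it is holomorphic for $|\lambda|\le2r_0$. The spaces $\cH$ and $\cZ$ are orthogonal for $(\cdot,\cdot)_\flat$, and $R^\sharp_\lambda\fa=R^\sharp_\lambda(\fa-1)$. Hence \eqref{small} gives
\begin{equation}\label{Lest}
\|\sL_\lambda\|\le C\delta .
\end{equation}
For $u=(0,b)$ and $u_1=(0,b_1)$ in $\cH$ we introduce the reduced form
\begin{equation}\label{P}
\cP_\lambda[b,b_1]:=\lambda^2(u,u_1)+\int\omega\nu'\,b\,\ov{b_1}+\av\fa\,b(0)\ov{b_1(0)}+\big(\sF_\lambda^{-1}\sL_\lambda u,\ \sL_{-\bar\lambda}u_1\big).
\end{equation}
We equip $\cH$ with the norm $\cM[b]^{1/2}$, and write $\cP_\lambda[b]:=\cP_\lambda[b,b]$.

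\begin{lemma}\label{lem:P}
For $0<|\lambda|\le2r_0$, the kernels of $\cF_\lambda$ and $\cP_\lambda$ are isomorphic. Moreover $\cP_\lambda=\cP(\varkappa)$ is a holomorphic function of $\varkappa:=\lambda^2$, and
\begin{equation}\label{Pder}
\cP(\varkappa)^*=\cP(\bar\varkappa),\qquad\frac{d\cP}{d\varkappa}=\cM+\cO(\delta)\qquad\text{for }|\varkappa|\le r_0^2 .
\end{equation}
\end{lemma}

\begin{proof}
For $u\in\cH$, the only $v\in\cZ$ such that $\cF_\lambda[u+v,\cdot\,]$ vanishes on $\cZ$ is $v=-\lambda^{-1}\sF_\lambda^{-1}\sL_\lambda u$. By \eqref{sym}, $\lambda\cF_\lambda[v,u_1]=-(v,\sL_{-\bar\lambda}u_1)$. Together with \eqref{HH} this gives
\[
\lambda^2\cF_\lambda[u+v,u_1]=\cP_\lambda[b,b_1],
\]
which proves the first claim.

The reflection $\cS$ fixes every element of $\cH$ and preserves $\cZ$. By \eqref{sym}, replacing $\lambda$ by $-\lambda$ replaces $v$ by $\cS v$ and leaves the last display unchanged. So $\cP_\lambda$ is even in $\lambda$. Again by \eqref{sym}, $\sF_\lambda^*=\sF_{-\bar\lambda}$, and thus $\cP_\lambda^*=\cP_{-\bar\lambda}$.

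The last term in \eqref{P} is holomorphic in $\varkappa$ and of size $\cO(\delta^2)$ for $|\varkappa|\le4r_0^2$, by Lemma \ref{lem:inv} and \eqref{Lest}. Cauchy's estimate bounds its derivative by $C\delta^2$ for $|\varkappa|\le r_0^2$. Finally $(u,u)=(1+\cO(\e))\cM[b]$.
\end{proof}

It remains to compute $\cP(0)$. Its second and fourth terms are each of size $\gamma^2$, which may be much larger than $\gamma\e^2$. The next lemma shows that these contributions cancel.

\begin{lemma}\label{lem:P0}
For all $b\in\cH$,
\begin{equation}\label{P0}
\Big|\cP(0)[b]+\int\omega\,U_S'\,|b|^2-|b(0)|^2\Big|\le C\gamma\e^2\delta\,\|b\|_{L^2}^2+C\e\,|b(0)|^2 .
\end{equation}
\end{lemma}

\begin{proof}
Let $u=(0,b)$ and consider the streak $v_*:=(\omega b,0)\in\cZ$. It is divergence free and independent of $\alpha$, so $\cK_\lambda[v_*,v]=0$ for all $v=(\ta,\tb)\in\cZ$. By \eqref{comp} and \eqref{HZ},
\[
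(\sF_0v_*,v)=\int\omega b\,E\,\ov{(\ta+\sk\tb)},\qquad(\sL_0u,v)=\int\omega b\,\ov{\ta}+b(0)\big\langle R^\sharp_0\fa\ \ov{\tb}\big\rangle_0 .
\]
Hence, by \eqref{small}, the difference $r:=\sL_0u-\sF_0v_*$ satisfies $\|r\|\le C\e(\gamma\|b\|_{L^2}+|b(0)|)$. Since $\sF_0$ is self-adjoint,
\[
(\sF_0^{-1}\sL_0u,\sL_0u)=2\RE(\sL_0u,v_*)-(\sF_0v_*,v_*)+(\sF_0^{-1}r,r)=\int\omega^2(2-E)|b|^2+\cO(\|r\|^2).
\]
Now $2-E=1/E-(1-E)^2/E=1/E+\cO(\e^2)$. Inserting this in \eqref{P} and using Lemma \ref{lem:I}, we find
\[
\cP(0)[b]=-\int\omega\,\cI\,|b|^2+\av\fa\,|b(0)|^2+\cO\big(\e^2\gamma^2\|b\|_{L^2}^2+\e^2|b(0)|^2\big).
\]
The claim follows from \eqref{small} and \eqref{small2}.
\end{proof}

\subsection{Proof of the Complete Spectral Theorem}

\begin{proof}[Proof of Theorem \ref{thm:complete}]
(i) Let $\lambda$ be an eigenvalue with $\RE\lambda>0$ and $|\lambda|<r_0$. By Lemmata \ref{lem:equiv} and \ref{lem:P} there is $b\ne0$ with $\cP(\varkappa)[b]=0$, where $\varkappa=\lambda^2$. The form $\cP(\RE\varkappa)$ is Hermitian. Integrating \eqref{Pder} along the vertical segment from $\RE\varkappa$ to $\varkappa$, we get
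\[
0=\IM\cP(\varkappa)[b]=(1+\cO(\delta))\,\cM[b]\,\IM\varkappa .
\]
Thus $\varkappa$ is real, and so is $\lambda$, because $\RE\lambda>0$.

(ii) For $\varkappa\in[0,r_0^2]$, let $p_1(\varkappa)\le p_2(\varkappa)\le\dots$ be the min-max values of $\cP(\varkappa)$ relative to $\cM$. By \eqref{P0} the form $\cP(0)$ is compact on $\cH$, so $p_j(0)\le0$ and $p_j(0)\to0$. We claim that
\begin{equation}\label{pj}
|p_j(0)+\sigma_j^2|\le C\gamma\e^2\delta\qquad\text{for all }j .
\end{equation}
Restricting to $b(0)=0$ in \eqref{P0} gives $p_j(0)\le-\sigma_j^2+C\gamma\e^2\delta$. For the opposite bound, write
\[
b=b^0+b(0)\,\frac{\sinh\ell(\beta+d)}{\sinh\ell d},\qquad b^0\in H^1_0(-d,0).
\]
This decomposition is orthogonal for $\cM$. Since $|\omega U_S'|\le C\gamma\e^2$, Young's inequality gives
\[
\int\omega\,U_S'\,|b|^2\le\int\omega\,U_S'\,|b^0|^2+C\gamma^2\e^4\|b^0\|^2_{L^2}+\tfrac12|b(0)|^2 .
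\]
By \eqref{P0}, it follows that $\cP(0)[b]\ge-\int\omega U_S'|b^0|^2-C\gamma\e^2\delta\,\cM[b]$. The min-max values on $\cH$ of the form $b\mapsto-\int\omega U_S'|b^0|^2$ are the numbers $-\sigma_j^2$. This proves \eqref{pj}. In particular $|p_j(0)|\le C\gamma\e^2$.By \eqref{Pder}, each function $p_j$ is increasing, with difference quotients $1+\cO(\delta)$. For small $\delta$ it therefore has exactly one zero $\varkappa_j\in[0,r_0^2)$, and
\begin{equation}\label{zero}
\varkappa_j=-p_j(0)\,(1+\cO(\delta)).
\end{equation}
For $\varkappa>0$ we have $\lim_jp_j(\varkappa)\ge\varkappa/2$. So $0$ lies below the essential spectrum of $\cP(\varkappa)$, and $\dim\ker\cP(\varkappa)$ is the number of indices $j$ with $\varkappa_j=\varkappa$. By Lemmata \ref{lem:equiv} and \ref{lem:P} we conclude that $\lambda_j^2=\varkappa_j$ for all $j$. Estimate \eqref{rate} now follows from \eqref{pj} and \eqref{zero}.
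\end{proof}

\appendix
\section{Expansion of the Stokes waves with weak vorticity}\label{app}

We check that the small waves constructed by Dubreil-Jacotin \cite{DJ}, see also \cite{CS}, satisfy \eqref{weak}.

\begin{lemma}
Let $d_0>0$, $c_0:=\sqrt{\tanh d_0}$ and $m:=c_0d_0$, and let $\mathsf w\in C^\infty([-m,0])$ with $\max|\mathsf w|=1$. There is $M>0$ such that, for all small $\e,\gamma\ge0$, there exists a regular Stokes wave with shear $\omega=\gamma\mathsf w(s)$ and mean depth $d=d_0+\cO(\e+\gamma)$ that satisfies \eqref{weak}.
\end{lemma}

\begin{proof}
Measure heights from the bed. A regular wave corresponds to a function $h(x,s)$ on $\T\times[-m,0]$, even in $x$ and with $h_s>0$, that solves
\[
(1+h_x^2)h_{ss}-2h_xh_sh_{xs}+h_s^2h_{xx}=\gamma\mathsf w\,h_s^3,\qquad h|_{s=-m}=0,\qquad\big(1+h_x^2+(2h-\mathsf Q)h_s^2\big)\big|_{s=0}=0
\]
for some constant $\mathsf Q$; see \cite{CS}. The laminar solutions are
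\[
H(s;\kappa,\gamma)=\int_{-m}^s\Big(\kappa-2\gamma\int_0^{s_1}\mathsf w\Big)^{-1/2}ds_1,\qquad\mathsf Q=\kappa+2H(0).
\]
At $\gamma=0$, the problem linearized at $H$ is
\[
\kappa\chi_{ss}+\chi_{xx}=0,\qquad\chi|_{s=-m}=0,\qquad(\chi-\kappa^{3/2}\chi_s)|_{s=0}=0 .
\]
It defines a Fredholm operator of index zero on the even functions of class $C^{3,1/2}$ that vanish on the bed. At $\kappa=c_0^2$ its kernel is spanned by
\[
\chi:=\frac{\sinh((s+m)/c_0)}{\sinh d_0}\cos x ,
\]
because $\tanh(nd_0)/n$ is strictly decreasing in $n\geq1$ and smaller than $d_0$. The transversality condition of Crandall--Rabinowitz \cite{CR} holds, because $\kappa-\tanh(m/\sqrt\kappa)$ has a positive derivative.

As in \cite{CR}, we insert $h=H+\e(\chi+\psi)$, with $\psi$ in a complement of the kernel, divide by $\e$, and apply the implicit function theorem, with $\gamma$ as an additional parameter. We obtain solutions with $\kappa=c_0^2+\cO(\delta)$ and $\|\psi\|_{C^3}=\cO(\delta)$. They are smooth by elliptic regularity.

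Now move the origin of $y$ to the mean surface level. Then $d=d_0+\cO(\delta)$, $\nu(0)=c+\cO(\delta)$, and $(s+m)/c_0=\beta+d+\cO(\delta)$ in $C^3$. In the variables $(x,\beta)$, formulas \eqref{coords} give
\[
y=\beta+\e\phi(\beta)\cos x+\cO(\e\delta),\qquad\alpha=\int_0^x\pa_\beta y\,dx'=x+\e\phi'(\beta)\sin x+\cO(\e\delta),
\]
with remainders in $C^2$. Inverting the second relation gives \eqref{weak}.
\end{proof}

\end{document}
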